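\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{property}{Property}[section]
\numberwithin{equation}{section}

\newcommand{\Cn}{\mathbb C^n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lv}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Integrability of $m$-subharmonic functions]
{Cut-off and optimal integrability for subsolutions of complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove B{\l}ocki's conjecture that $m$-subharmonic functions in $\Cn$ are locally in $L^q$ for every $q<nm/(n-m)$. For $m\ge2$ we also show that their gradients are locally in $L^q$ for every $q<2$. Both ranges are optimal, and both results hold on every Hermitian manifold. The proof rests on a cut-off theorem with logarithmic cost, valid for all unitarily invariant convex elliptic cones, which we derive from the Bellman representation of the cone.
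\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Settings and background}
This paper deals with the size of the singularities of subsolutions to the complex $m$-Hessian equation. Let $(X,\omega)$ be a Hermitian manifold of dimension $n$. A smooth real function $u$ is $m$-subharmonic if
\begin{equation}\label{msh}
(dd^cu)^j\wedge\omega^{n-j}\ge0,\qquad 1\le j\le m.
\end{equation}
General $m$-subharmonic functions are locally decreasing limits of smooth ones. The cases $m=1$ and $m=n$ give the subharmonic and the plurisubharmonic functions, whose integrability is classical. We therefore suppose that $2\le m<n$ and put
\[
p=\frac{nm}{n-m}.
\]

In Euclidean space the fundamental solution $-|z|^{2-2n/m}$ belongs to $L^q_{loc}$ exactly when $q<p$. B{\l}ocki \cite{Bl} conjectured that every $m$-subharmonic function is in $L^q_{loc}$ for these $q$, and he proved it for $q<m$. See also the problem list \cite{DGZ}. Dinew and Ko{\l}odziej \cite{DK} obtained the range $q<n/(n-m)$. They also proved the conjecture for functions that are bounded near the boundary of the domain. \AA hag and Czy\.z \cite{AC} treated classes of finite energy, and Fang \cite{Fa} obtained the range $q<n/(n-m)$ on compact Hermitian manifolds. To our knowledge, no range beyond $q<\max\{m,n/(n-m)\}$ was known without extra hypotheses.

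The real counterpart was settled by Trudinger and Wang \cite{TW}, who proved optimal gradient bounds for $k$-convex functions. In the complex case gradient bounds cannot give the conjecture. The gradient of $\log|z_1|$ is not in $L^2_{loc}$, so the Sobolev embedding stops at $2n/(n-1)<p$.

The difficulty lies in singularities that reach the boundary. The method of \cite{DK} needs a bound on the Hessian mass, which follows from Stokes' theorem if $u$ is bounded on a spherical shell. One would like to change a general $u$ on such a shell so that it becomes bounded there, but the usual cut-off procedures destroy (\ref{msh}).

We construct a cut-off by means of an idea from Zhou's work \cite{Zh} on the Dirichlet problem for degenerate Hessian equations. Following Krylov \cite{Kr}, Zhou writes the equation as a Bellman equation. Its set of controls is invariant under unitary maps, so the noise driving one of two nearby controlled diffusions may be rotated and rescaled. He uses this freedom to cancel the terms that blow up at the boundary.

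\subsection{Main results}
We use the same freedom to compare the values of a subsolution at two interior points. Theorem \ref{main} gives the following estimates, locally, for a negative $m$-subharmonic function $u$ normalized in $L^1$.
\begin{itemize}
\item The set $\{u<-t\}$ has measure $O(t^{-p}(\log t)^{2p-1})$. Hence $u\in L^q_{loc}$ for all $q<p$, which is B{\l}ocki's conjecture.
\item The set $\{|\nabla u|>t\}$ has measure $O(t^{-2}\log t)$. Hence $u\in W^{1,q}_{loc}$ for all $q<2$.
\end{itemize}
The metric need not be flat or K\"ahler.

The main tool is Theorem \ref{cut}. It says that, after a regularization at scale $\delta$, the function $u$ can be raised to the level $-N\log(1/\delta)$ on a shell without being changed on the inner ball. We take $\delta$ to be a power of $1/t$, so the cost does not affect the exponents. Theorem \ref{gcut} extends this to all unitarily invariant convex elliptic cones.

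Several ingredients have earlier sources. Suprema over balls of variable radius go back to Caffarelli \cite{Ca}. Extracting a strict inequality from the penalization in a two-point comparison is the method of Ishii and Lions \cite{IL}. Regularizations of $m$-subharmonic functions on manifolds were used for H\"older estimates in \cite{CX,Xu}. The passage from Hessian mass to volume through an auxiliary Monge-Amp\`ere equation is due to Dinew and Ko{\l}odziej \cite{DK}.

\subsection{Brief outline of the paper}
Section \ref{s2} states the results for the $m$-Hessian cone, shows that they are optimal, and deduces the integrability from the cut-off theorem. Section \ref{s3} proves the cut-off theorem for general cones and does not use the lemmas of Section \ref{s2}. Section \ref{s4} contains some consequences.

\subsection{Notation}
\begin{itemize}
\item $\ip\eta\zeta=\sum\eta_j\bar\zeta_j$ on $\Cn$. The Euclidean ball is $B(z,r)$, and $B_r=B(0,r)$. The measure of a set $E$ is $|E|$.
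\item $\mathbb H^n$ is the space of Hermitian $n\times n$ matrices, and $T^*$ is the adjoint of $T$. A \emph{similarity} is a positive multiple of a unitary matrix.
\item For a real function $f$, at a given point,
\[
\partial f(\eta)=\sum f_{z_j}\eta_j,\qquad \Lv f(\eta)=\sum f_{z_j\bar z_k}\eta_j\bar\eta_k=\ip{H_f\eta}\eta,
\]
with $H_f\in\mathbb H^n$. For $a\in\mathbb H^n$ we put $L^af=\tr(aH_f)$.
\item $dd^c=i\partial\bar\partial$. In coordinates, $\omega$ corresponds to the Hermitian form $|\eta|_z^2=\ip{g(z)\eta}\eta$, with $\omega=dd^c|z|^2$ when $g=I$.
\item $\sigma_j(f)$ is the $j$-th elementary symmetric function of the eigenvalues of $H_f$ relative to $g$. Thus $\sigma_0=1$ and $\binom nj(dd^cf)^j\wedge\omega^{n-j}=\sigma_j(f)\,\omega^n$. We write $\Delta_\omega f=\sigma_1(f)$.
\item In local arguments, $c$, $C$ and the constants in $O(\cdot)$ depend only on $n$ and on the fixed sets involved. Constants $N$ may also depend on the small number $\e=\e(n)$ introduced below.
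\end{itemize}

\section{Subsolutions of the complex $m$-Hessian equation}\label{s2}

\subsection{G{\aa}rding cones and $m$-subharmonic functions}
We first collect the known facts that will be used.

\begin{definition}
The G{\aa}rding cone $\Gamma_m\subset\mathbb R^n$ is the set where $\sigma_1,\dots,\sigma_m$ are positive. Condition (\ref{msh}) says that the eigenvalues of $H_u$ relative to $g$ lie in $\overline\Gamma_m$.
\end{definition}

\begin{property}\label{p1}
The matrices in $\mathbb H^n$ with eigenvalues in $\overline\Gamma_m$ form a closed convex cone that contains the nonnegative matrices. Deleting one entry from a vector of $\Gamma_j$, $j\ge2$, gives a vector of $\Gamma_{j-1}$ in one variable less.
\end{property}

For nonsmooth $m$-subharmonic functions we refer to \cite{Bl} in the Euclidean case and to \cite{GN} in general. They are always assumed locally integrable. We need only the following fact, which is obtained by convolution in the Euclidean case and is proved in \cite{GN} for Hermitian metrics.

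\begin{property}\label{p2}
Each point of $X$ has a neighborhood on which every $m$-subharmonic function on $X$ is a decreasing limit of smooth $m$-subharmonic functions.
\end{property}

The next statement combines the existence theorem of \cite{CKNS} with Ko{\l}odziej's uniform estimate \cite{Ko}.

\begin{property}\label{p3}
Let $f\in C^\infty(\overline B_4)$ be positive, with $\int f\log^{n+1}(e+f)\le2$. Then there is a plurisubharmonic $w\in C^\infty(\overline B_4)$ with $\det H_w=f$ and $-C_0\le w\le0$, where $C_0=C_0(n)$.
\end{property}

\subsection{Assumptions and theorems}

\begin{theorem}\label{main}
Let $(X,\omega)$ be a Hermitian manifold of dimension $n$, let $K\subset X$ be compact, and let $2\le m<n$. There is a constant $N_K=N_K(X,\omega,K,m)$ such that every $m$-subharmonic $u\le0$ with $\|u\|_{L^1(X)}\le1$ satisfies, for all $t\ge2$,
\begin{align}
|K\cap\{u<-t\}|&\le N_K\,t^{-p}(\log t)^{2p-1},\label{e1}\\
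|K\cap\{|\nabla u|>t\}|&\le N_K\,t^{-2}\log t.\label{e2}
\end{align}
Consequently every $m$-subharmonic function lies in $L^q_{loc}$ for $1\le q<nm/(n-m)$ and in $W^{1,q}_{loc}$ for $1\le q<2$.
\end{theorem}

The last assertion follows because $m$-subharmonic functions are locally bounded above. The estimates are local, and we prove them under the following normalization.

\begin{assumption}[Almost flat metric]\label{flat}
The metric is defined on $B_5$ and satisfies
\[
g(0)=I,\qquad |Dg|\le\e,\qquad |D^2g|\le\e^2 .
\]
\end{assumption}

Here $\e=\e(n)\in(0,1/100)$ is subject to finitely many smallness conditions that appear in the proofs. In particular $I/2\le g\le2I$. The assumption can be arranged near any point by a linear change of coordinates, a dilation, and multiplication of $\omega$ by a constant. These operations preserve $m$-subharmonicity.

\begin{theorem}\label{cut}
Under Assumption \ref{flat}, let $u<0$ be smooth, integrable and $m$-subharmonic in $B_5$, and let $0<\delta<\e/8$. Then there is a smooth $m$-subharmonic function $v$ in $B_4$ such that
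\begin{align}
u\le v&<0&&\text{in }B_4,\label{c1}\\
v(z)&\le\sup_{B(z,3\delta)}u&&\text{for }z\in B_1,\label{c2}\\
v&\ge-N\log(1/\delta)\,\|u\|_{L^1(B_5)}&&\text{in }B_4\setminus B_2.\label{c3}
\end{align}
\end{theorem}

By Property \ref{p1}, this is a special case of Theorem \ref{gcut} below.

\subsection{Optimality of the estimates}
In both examples the metric is Euclidean.

\begin{example}[Optimality of the exponents]
The $m$-subharmonic function $-|z|^{2-2n/m}$ is not in $L^p_{loc}$. The plurisubharmonic function $\log|z_1|$ is not in $W^{1,2}_{loc}$.
\end{example}

\begin{example}[Necessity of the logarithm in Theorem \ref{cut}]
Let $u=\frac12\log(|z_1|^2+\delta^2)-\log6$. Suppose that a smooth $m$-subharmonic $v$ satisfies (\ref{c1}), (\ref{c2}) and $v\ge-A$ in $B_4\setminus B_2$. In $B_1$ we have $v\le\log\delta$ where $|z_1|=\delta$, and $v\ge-\log24$ where $|z_1|=1/4$. Hence $\int_{B_{1/2}}|\nabla v|^2\ge c\log(1/\delta)$ for small $\delta$. Estimate (\ref{energy}) below then forces $1+A\ge N^{-1}\log(1/\delta)$.
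\end{example}

\begin{remark}
We do not know whether the logarithmic factors in (\ref{e1}) and (\ref{e2}) can be removed.
\end{remark}

\subsection{Proof of Theorem \ref{main}}
Assumption \ref{flat} is in force throughout this subsection. The first lemma controls the torsion terms. Inequalities of this type appear in \cite{KN}.

\begin{lemma}\label{form}
Let $h$ be smooth and $j$-subharmonic, and let $\Psi$ be a form of bidegree $(n-j+1,n-j+1)$. Then
\[
|(dd^ch)^{j-1}\wedge\Psi|\le C|\Psi|\,\sigma_{j-1}(h)\,\omega^n .
\]
\end{lemma}

\begin{proof}
The case $j=1$ is trivial. For $j\ge2$ we diagonalize $dd^ch$ with respect to $\omega$ at a point. It suffices to bound each product of $j-1$ entries of $\lambda\in\Gamma_j$, with distinct indices, by $C\sigma_{j-1}(\lambda)$.

Let $\lambda_1\ge\dots\ge\lambda_n$. Property \ref{p1} gives $\lambda_j+\dots+\lambda_n>0$. Thus $\lambda_j>0$ and $|\lambda_i|\le n\lambda_j$ for $i\ge j$, so each such product has modulus at most $C\lambda_1\cdots\lambda_{j-1}$. Since $\lambda'=(\lambda_2,\dots,\lambda_n)\in\Gamma_{j-1}$,
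\[
\sigma_{j-1}(\lambda)=\lambda_1\sigma_{j-2}(\lambda')+\sigma_{j-1}(\lambda')\ge\lambda_1\sigma_{j-2}(\lambda').
\]
Iterating, we get $\sigma_{j-1}(\lambda)\ge\lambda_1\cdots\lambda_{j-1}$.
\end{proof}

Next comes an inequality of Chern-Levine-Nirenberg type that requires a bound only on a shell.

\begin{lemma}\label{mass}
Let $2\le k\le n$. Let $h\le0$ be smooth and $k$-subharmonic in $B_4$, with $h\ge-A$ in $B_4\setminus B_2$. Then
\[
\int_{B_3}\big(\sigma_k(h)+|h|\,\sigma_{k-1}(h)\big)\le CA^{k-1}\|h\|_{L^1(B_4)} .
\]
\end{lemma}

\begin{proof}
For $\psi\in C_0^\infty(B_4)$ and $1\le j\le k$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int\psi\,(dd^ch)^j\wedge\omega^{n-j}=\int h\,(dd^ch)^{j-1}\wedge dd^c(\psi\,\omega^{n-j}).
\end{equation}
By Lemma \ref{form}, the right side is at most $C_\psi\int_{\operatorname{supp}\psi}|h|\sigma_{j-1}(h)$. Induction on $j$ shows that, for each compact $F\subset B_4\setminus\overline B_2$,
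\begin{equation}\label{shell}
\int_F\sigma_j(h)\le C_FA^{j-1}\|h\|_{L^1(B_4)},\qquad1\le j\le k.
\end{equation}

Now take $j=k$ in (\ref{stokes}), with $\psi\ge0$ equal to $1+|z|^2$ on $B_3$. On $B_3$ we have $dd^c(\psi\,\omega^{n-k})=\omega^{n-k+1}+O(\e)$. Since $h\le0$, Lemma \ref{form} shows that for small $\e$ the integrand on the right of (\ref{stokes}) is at most $-c|h|\sigma_{k-1}(h)\,\omega^n$ there. On $F=\operatorname{supp}\psi\setminus B_3$ it is at most $CA\sigma_{k-1}(h)\,\omega^n$. We conclude by (\ref{shell}) with $j=k-1$.
\end{proof}

We also use three standard facts about the uniformly elliptic operator $\Delta_\omega$. Let $f$ be smooth on $B_R$, and let $R'<R\le5$. For $0<\tau\le1$,
\begin{equation}\label{l1}
\|\nabla f\|_{L^1(B_{R'})}\le C\big(\tau\|\Delta_\omega f\|_{L^1(B_R)}+\tau^{-1}\|f\|_{L^1(B_R)}\big).
\end{equation}
This is the interior $W^{1,1}$ estimate, applied on balls of radius $c\tau$ and summed. If $\Delta_\omega f\ge0$ and $B(z,2r)\subset B_R$, then
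\begin{equation}\label{l2}
\|\Delta_\omega f\|_{L^1(B_{R'})}\le C\|f\|_{L^1(B_R)},\qquad
\sup_{B(z,r)}f\le\frac C{r^{2n}}\int_{B(z,2r)}|f| .
\end{equation}
The first inequality follows by integration by parts, and the second is the local maximum principle \cite[Theorem 9.20]{GT}.

\begin{lemma}\label{close}
If $\|u\|_{L^1(B_5)}\le1$ in Theorem \ref{cut}, then
\[
\|v-u\|_{L^1(B_1)}\le C\delta,\qquad\|\nabla(v-u)\|_{L^1(B_{1/2})}\le C\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
By (\ref{l1}) and (\ref{l2}), $\|\nabla u\|_{L^1(B_2)}\le C$. For $z\in B_1$, apply (\ref{l2}) to $u-u(z)$ and use (\ref{c1}) and (\ref{c2}). This gives
\[
0\le v(z)-u(z)\le C\delta^{-2n}\int_{B_{6\delta}}|u(z+\xi)-u(z)|\,d\xi .
\]
Integration in $z$ proves the first bound. Since $|v|\le|u|$, both $\Delta_\omega u$ and $\Delta_\omega v$ have norm at most $C$ in $L^1(B_1)$. The second bound now follows from (\ref{l1}) with $\tau=\delta^{1/2}$.
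\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $u<0$ is smooth on $B_5$, with $\|u\|_{L^1(B_5)}\le1$. It suffices to treat large $t$. Let $v$ be given by Theorem \ref{cut} with $\delta=t^{-p}$, and put $\ell=\log(e+t^p)$. Then $v\ge-A$ in $B_4\setminus B_2$, where $A=N\ell$.

We estimate the measure of the open set $E=B_1\cap\{v<-t\}$, and may assume $|E|\ge t^{-p}$. Let $f_0=|E|^{-1}\ell^{-n-1}$, so that $\log(e+f_0)\le\ell$. Choose a compact $E'\subset E$ with $|E'|\ge|E|/2$, and a smooth $f$ on $\overline B_4$ with
\[
0<f\le f_0,\qquad f=f_0\ \text{ on }E',\qquad\int f\le2f_0|E| .
\]
Property \ref{p3} applies to $f$ and provides $w$. The function $W=tw/(2C_0)-1$ is plurisubharmonic, and $-t/2-1\le W\le-1$.

Let $\vartheta$ be smooth and convex on $\mathbb R$, with $\vartheta(x)=|x|$ for $|x|\ge1/2$. Form the regularized maximum
\[
h=\tfrac12\big(v+W+\vartheta(v-W)\big).
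\]
It is $m$-subharmonic by Property \ref{p1}. It satisfies $v\le h<0$, and $h=W$ on $E$ when $t\ge3$. On $E'$, Maclaurin's inequality gives $\sigma_m(h)\ge c(\det H_W)^{m/n}\ge c\,t^mf_0^{m/n}$. Lemma \ref{mass} with $k=m$ therefore yields
\[
t^m|E|^{1-m/n}\ell^{-(n+1)m/n}\le N\ell^{m-1},
\]
that is, $|E|\le Nt^{-p}\ell^{2p-1}$. By Lemma \ref{close},
\begin{equation}\label{loc1}
|B_1\cap\{u<-2t\}|\le|E|+C\delta/t\le Nt^{-p}\ell^{2p-1}.
\end{equation}

We turn to the gradient. Since $p>2$, (\ref{loc1}) implies $\int_{B_1}v^2\le\int_{B_1}u^2\le N$. Integrate the identity $2|\partial v|_\omega^2=\Delta_\omega(v^2)+2|v|\Delta_\omega v$ against a cut-off function, and apply Lemma \ref{mass} with $k=2$. We obtain
\begin{equation}\label{energy}
\int_{B_{1/2}}|\nabla v|^2\le C\int_{B_1}\big(v^2+|v|\Delta_\omega v\big)\le N(1+A).
\end{equation}
As $\delta^{1/2}\le1/t$, Lemma \ref{close} now gives
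\begin{equation}\label{loc2}
|B_{1/2}\cap\{|\nabla u|>2t\}|\le N\ell\,t^{-2}+C\delta^{1/2}t^{-1}\le N\ell\,t^{-2}.
\end{equation}

Finally let $u$ be as in the theorem. Cover $K$ by finitely many coordinate balls $B_{1/2}$ such that Assumption \ref{flat} holds and Property \ref{p2} applies near $\overline B_5$. Let $u_j\downarrow u$ be smooth and $m$-subharmonic there. For large $j$ the functions $u_j-1$ are negative on $\overline B_5$, by compactness, and their $L^1$ norms are bounded independently of $u$. By (\ref{l1}) and (\ref{l2}), $\nabla u_j\to\nabla u$ in $L^1(B_{1/2})$. We apply (\ref{loc1}) and (\ref{loc2}) to a fixed multiple of $u_j-1$. Fatou's lemma then gives (\ref{e1}) and (\ref{e2}).
\end{proof}

\section{The cut-off theorem under general settings}\label{s3}

\subsection{Statement of the result}
Let $n\ge2$. The construction uses only the following properties of the cone.

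\begin{assumption}\label{cone}
$\Theta\subsetneq\mathbb H^n$ is a closed cone with these properties.
\begin{enumerate}
\item (Ellipticity) $\Theta$ contains all nonnegative matrices.
\item (Convexity) $\Theta+\Theta\subset\Theta$.
\item (Symmetry) $U\Theta U^*=\Theta$ for every unitary $U$.
\end{enumerate}
\end{assumption}

Put $S(z)=g(z)^{-1/2}$. We call a smooth function $u$ \emph{admissible} at $z$ if $S(z)H_u(z)S(z)\in\Theta$. This condition involves only the eigenvalues of $H_u$ relative to $g$, so it does not depend on the holomorphic coordinates.

\begin{theorem}\label{gcut}
Under Assumptions \ref{flat} and \ref{cone}, let $u<0$ be smooth, integrable and admissible in $B_5$, and let $0<\delta<\e/8$. Then there is a smooth admissible function $v$ in $B_4$ satisfying (\ref{c1})--(\ref{c3}). The constants $\e$ and $N$ depend only on $n$.
\end{theorem}

\subsection{Proof of Theorem \ref{gcut}}
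We first express admissibility as a Bellman inequality, as in \cite{Kr,Zh}. Define the dual cone and the cone of controls at $z$ by
\[
\Theta^*=\{a\in\mathbb H^n:\tr(aH)\ge0\text{ for all }H\in\Theta\},\qquad\mathbb A_z=S(z)\Theta^*S(z).
\]

\begin{lemma}\label{bell}
\begin{enumerate}
\item The matrices in $\mathbb A_z$ are nonnegative, and the positive definite ones are dense in $\mathbb A_z$.
\item A smooth function $u$ is admissible at $z$ if and only if
\[
\inf\{L^au(z):a\in\mathbb A_z,\ \tr a=1\}\ge0.
\]
\item Let $u$ be admissible at $x$, let $a\in\mathbb A_z$, and let $T=S(x)RS(z)^{-1}$ with $R$ a similarity. Then $f(\eta)=u(x+T\eta)$ satisfies $L^af(0)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Ellipticity shows that $\Theta^*$ consists of nonnegative matrices. As $\Theta\ne\mathbb H^n$, the cone $\Theta^*$ has a nonzero element, and averaging it over the unitary group gives $I\in\Theta^*$. This proves (1). Assertion (2) is the bipolar theorem. For (3), we have $L^af(0)=\tr(TaT^*H_u(x))$, and $TaT^*\in\mathbb A_x$ because $R\Theta^*R^*=\Theta^*$.
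\end{proof}

The next lemma selects the similarity that produces a strict gain. Given $a\ge0$ with $\tr a=1$, write $a=\sum_l\eta_l\eta_l^*$ and put $\mathsf E\,F(\eta)=\sum_lF(\eta_l)$. Thus $\mathsf E|\eta|^2=1$ and $L^af=\mathsf E\,\Lv f(\eta)$.

\begin{lemma}\label{gain}
Let $\nu$ be a unit vector, let $\Pi$ be the orthogonal projection onto the complex hyperplane $\nu^\perp$, and let $1\le M_1\le M$ and $0\le M_2\le M$. There is a similarity $R=I+P$ with $\|P\|\le1$ such that
\[
Q:=\mathsf E\Big[|\ip{P\eta}\nu|^2+M_1\re\big(\ip\eta\nu\overline{\ip{P\eta}\nu}\big)-M_2|\Pi P\eta|^2\Big]\ge\frac1{64n^2M^3}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=\mathsf E|\ip\eta\nu|^2$ and $\tau=1/(4nM)$.

If $\alpha\ge\tau$ we use a dilation. For $P=\theta I$ with $\theta=\alpha/(2M)$,
\[
Q\ge\theta\alpha-M\theta^2=\frac{\alpha^2}{4M}\ge\frac1{64n^2M^3}.
\]

If $\alpha<\tau$ we use a rotation. There is a unit vector $\nu'\perp\nu$ with
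\[
\mathsf E|\ip\eta{\nu'}|^2\ge\frac{1-\alpha}{n-1}\ge\frac1n .
\]
Write $\eta'=\ip\eta\nu$ and $\eta''=\ip\eta{\nu'}$. After multiplying $\nu'$ by a unimodular number we may assume $\re\mathsf E\,\eta'\overline{\eta''}=0$. Let $\theta\in(0,\pi/2)$ satisfy $\sin^2\theta=\tau$, and put $\gamma=1-\cos\theta\le\tau$. Define $P$ by
\[
P\eta=(-\gamma\eta'+\eta''\sin\theta)\,\nu-(\eta'\sin\theta+\gamma\eta'')\,\nu' .
\]
Then $I+P$ is unitary and $\|P\|^2=2\gamma\le1$. The mixed terms have zero average, so
\[
\mathsf E|\ip{P\eta}\nu|^2\ge\frac\tau n,\qquad
\mathsf E\re\big(\eta'\overline{\ip{P\eta}\nu}\big)=-\gamma\alpha\ge-\tau^2,\qquad
\mathsf E|\Pi P\eta|^2\le2\tau^2 .
\]
Hence $Q\ge\tau/n-3M\tau^2=1/(16n^2M)$.
\end{proof}

We now prove Theorem \ref{gcut} in four steps.
\begin{enumerate}
\item Define a continuous function $v_0$ as the maximum of a near term and a far term.
\item Verify the Bellman inequality where the near term attains the maximum.
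\item Verify it where only the far term does.
\item Mollify $v_0$.
\end{enumerate}

\begin{proof}[Step 1]
Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=0$ on $B_{3/2}$ and $\chi=1$ outside $B_{7/4}$. Put
\[
\rho(y)=\delta e^{\e|y|^2/2},\qquad d(y)=\e\chi(y),\qquad\phi(s)=\frac{s^2}{1+s},\qquad\Lambda=2\log\frac1\delta .
\]
Note that $\delta\le\rho\le2\delta$ on $B_5$. For $y\in\overline B_{9/2}$ and $\delta\le|x-y|\le1/4$, define
\[
V(x,y)=\frac{\Lambda\,u(x)}{\phi(s(x,y))},\qquad s(x,y)=\log\frac{d(y)^2}{|x-y|_y^2},
\]
if $|x-y|_y<d(y)$, and $V(x,y)=-\infty$ otherwise. Since $u<0$ and $\phi(0)=0$, the function $V$ is continuous with values in $[-\infty,0)$. Where it is finite, we have $|x-y|<2\e$ and $\phi(s)\le s\le\Lambda$. In particular
\begin{equation}\label{Vu}
V(x,y)\le u(x).
\end{equation}
Let
\[
v_1(y)=\max_{|x-y|\le\rho(y)}u(x),\qquad v_0(y)=\max\Big\{v_1(y),\ \max_xV(x,y)\Big\}.
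\]
The function $v_0$ is continuous and negative, and $v_0=v_1$ on $B_{3/2}$.

If $|y|\ge7/4$, the annulus $\e/8\le|x-y|\le\e/4$ contains a point with $|u(x)|\le N\|u\|_{L^1(B_5)}$, and $s(x,y)\ge\log8$ there. Therefore
\begin{equation}\label{low}
v_0(y)\ge-N\Lambda\|u\|_{L^1(B_5)}\qquad\text{for }7/4\le|y|\le9/2 .
\end{equation}
\renewcommand{\qedsymbol}{}
\end{proof}

Steps 2 and 3 establish the following claim.

\smallskip
\noindent\textbf{Claim.} \emph{Let $z\in B_4$, $y_0\in B(z,\delta)$ and $0\ne a\in\mathbb A_z$. There is a smooth function $\underline v$ near $y_0$ with $\underline v\le v_0$, $\underline v(y_0)=v_0(y_0)$ and $L^a\underline v(y_0)\ge0$.}
\smallskip

The control is taken at $z$ rather than at $y_0$. This will allow us to mollify although the metric is not constant.

\begin{proof}[Step 2]
Suppose that $v_0(y_0)=v_1(y_0)=u(x_0)$, where $|x_0-y_0|\le\rho(y_0)$. If this inequality is strict, the constant $\underline v=u(x_0)$ will do. Otherwise put $\xi=x_0-y_0$ and $r=|\xi|=\rho(y_0)$. As $x_0$ maximizes $u$ over the closed ball, the real gradient of $u$ at $x_0$ equals $\mu\xi$ for some $\mu\ge0$.

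Consider the vectors
\[
\xi_1=S(x_0)\xi,\qquad\xi_2=S(z)(\xi+\e r^2y_0).
\]
Since $|x_0-z|\le2r$, we have $|\xi_1-\xi_2|\le C\e r|\xi_1|$. Hence there is a similarity $R$ with $R^*\xi_1=\xi_2$ and $\|R-I\|\le C\e r$. Indeed, one can compose a dilation with an element of $SU(2)$ acting on a complex two-plane that contains $\xi_1$ and $\xi_2$. The matrix $T=S(x_0)RS(z)^{-1}$ satisfies
\begin{equation}\label{T}
(T-I)^*\xi=\e r^2y_0,\qquad\|T-I\|\le C\e r .
\end{equation}

For small $\eta$ let
\[
\kappa(\eta)=\log\rho(y_0+\eta)^2-\log|\xi+(T-I)\eta|^2 .
\]
Then $\kappa(0)=0$. By (\ref{T}), at the origin and for small $\e$,
\begin{align*}
\partial\kappa(\eta)&=\e\ip\eta{y_0}-r^{-2}\ip{(T-I)\eta}\xi=0,\\
\Lv\kappa(\eta)&\ge\e|\eta|^2-r^{-2}|(T-I)\eta|^2\ge(\e-C\e^2)|\eta|^2\ge0 .
\end{align*}
The point
\[
x(\eta)=y_0+\eta+e^{\kappa(\eta)/2}\big(\xi+(T-I)\eta\big)
\]
is at distance exactly $\rho(y_0+\eta)$ from $y_0+\eta$. Thus $\underline v(y_0+\eta):=u(x(\eta))$ touches $v_0$ from below at $y_0$. Since $\kappa$ and its first derivatives vanish at $0$, we have $x(\eta)=x_0+T\eta+\frac12\kappa(\eta)\xi+o(|\eta|^2)$. Consequently
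\[
\underline v(y_0+\eta)=u(x_0+T\eta)+\tfrac12\mu r^2\kappa(\eta)+o(|\eta|^2).
\]
Lemma \ref{bell} (3) gives $L^a\underline v(y_0)\ge0$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Step 3]
Suppose that $v_0(y_0)=V(x_0,y_0)>v_1(y_0)$. By (\ref{Vu}) we have $u(x_0)>v_1(y_0)$, and so $|x_0-y_0|>\delta$. Thus $x_0$ is an interior maximum point of $V(\cdot,y_0)$.

Make a linear change of coordinates so that $g(y_0)=I$. This changes distances, and the bounds on the derivatives of $g$ and $d$, by bounded factors. Then normalize $\tr a=1$. In the new coordinates write
\[
x_0-y_0=r\nu,\quad|\nu|=1,\qquad s=s(x_0,y_0)>0,\qquad\beta=\frac{\e r}{d(y_0)}=\e e^{-s/2}.
\]
We have $r<1$, $\e r\le\beta\le\e$ and $|z-y_0|\le Cr$.

From $\phi'=s(s+2)/(1+s)^2$ and $\phi''=2/(1+s)^3$ we compute
\[
M_1:=\frac{2(\phi')^2}{\phi\phi''}=(s+2)^2,\qquad M_2:=\frac{\phi'}{\phi''}=\frac{s(s+1)(s+2)}2 .
\]
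Both numbers are at most $M:=(s+2)^3$. Let $R=I+P$ be given by Lemma \ref{gain}, and put
\[
T=S(x_0)RS(z)^{-1}=I+P+O(\beta).
\]
For small $\eta$ define
\[
U(\eta)=u(x_0+rT\eta),\qquad\kappa(\eta)=s(x_0+rT\eta,\,y_0+r\eta),\qquad F=\frac U{\phi(\kappa)} .
\]
The function $\underline v(y_0+r\eta):=\Lambda F(\eta)$ touches $v_0$ from below at $y_0$. It remains to show that $L^aF(0)\ge0$. All derivatives below are taken at the origin, and $\phi,\phi',\phi''$ are evaluated at $s$.

The vanishing of the gradient of $V(\cdot,y_0)$ at $x_0$ means that
\[
\partial U(\eta)=|u(x_0)|\,\frac{\phi'}\phi\,\ip{T\eta}\nu .
\]
Substituting this in
\[
\Lv F=\frac{\Lv U}\phi-\frac{2\phi'}{\phi^2}\re(\partial U\,\overline{\partial\kappa})
+u(x_0)\Big[\Big(\frac{2(\phi')^2}{\phi^3}-\frac{\phi''}{\phi^2}\Big)|\partial\kappa|^2-\frac{\phi'}{\phi^2}\Lv\kappa\Big],
\]
we obtain
\begin{equation}\label{LF}
\Lv F=\frac{\Lv U}\phi+\frac{|u(x_0)|\phi''}{\phi^2}
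\Big[|\partial\kappa|^2-M_1\re\big((\ip{T\eta}\nu+\partial\kappa)\,\overline{\partial\kappa}\big)+M_2\Lv\kappa\Big].
\end{equation}

Up to an additive constant,
\[
\kappa(\eta)=2\log d(y_0+r\eta)-\log\big\langle g(y_0+r\eta)(\nu+(T-I)\eta),\ \nu+(T-I)\eta\big\rangle .
\]
Since $|Dd|+|D^2d|\le C\e$, the first and second $\eta$-derivatives of $\log d(y_0+r\eta)$ are $O(\beta)$. The same holds for $g(y_0+r\eta)$. Hence the first and second derivatives of $\kappa$ agree, up to $O(\beta)$, with those of $-\log|\nu+P\eta|^2$. That is,
\[
\partial\kappa(\eta)=-\ip{P\eta}\nu+O(\beta)|\eta|,\qquad
\Lv\kappa(\eta)=-|\Pi P\eta|^2+O(\beta)|\eta|^2 .
\]
In particular $\ip{T\eta}\nu+\partial\kappa(\eta)=\ip\eta\nu+O(\beta)|\eta|$. So the $\mathsf E$-average of the bracket in (\ref{LF}) is at least $Q-CM\beta$.

By Lemma \ref{bell} (3), $L^aU(0)\ge0$. Lemma \ref{gain} now gives
\[
L^aF(0)\ge\frac{|u(x_0)|\phi''}{\phi^2M^3}\Big[\frac1{64n^2}-C\e\,(s+2)^{12}e^{-s/2}\Big].
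\]
The function $(s+2)^{12}e^{-s/2}$ is bounded on $(0,\infty)$. The right side is therefore positive when $\e=\e(n)$ is small, and the claim is proved.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Step 4]
Let $v=v_0*\zeta$ on $B_4$, where $\zeta\ge0$ is a smooth kernel of integral one supported in $B_{\delta/2}$. Fix $z\in B_4$ and a positive definite $a\in\mathbb A_z$. By the claim, a smooth function that touches $v_0$ from above at a point of $B(z,\delta)$ has $L^a\ge0$ at that point. Thus $v_0$ is a viscosity subsolution of $L^av_0=0$ in $B(z,\delta)$.

In suitable linear coordinates $L^a$ is the Laplacian. Hence $L^av_0\ge0$ in $B(z,\delta)$ in the sense of distributions, and so $L^av(z)\ge0$. By Lemma \ref{bell} (1) and (2), $v$ is admissible at $z$.

For $|y-z|\le\delta/2$ we have $u(z)\le v_1(y)\le v_0(y)<0$, which gives (\ref{c1}). If moreover $z\in B_1$, then $v_0(y)=v_1(y)\le\sup_{B(z,3\delta)}u$, which gives (\ref{c2}). Finally, (\ref{c3}) follows from (\ref{low}).
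\end{proof}

\section{Consequences and further examples}\label{s4}

\subsection{Compact Hermitian manifolds}
Let $X$ be compact and connected, and let $\alpha$ be a smooth real $(1,1)$-form. Consider the smooth functions $\varphi$ with $\sup_X\varphi=0$ such that the eigenvalues of $\alpha+dd^c\varphi$ relative to $\omega$ lie in $\overline\Gamma_m$. They satisfy a uniform lower bound on $\Delta_\omega\varphi$, and hence a uniform $L^1$ bound (see \cite{KN}).

In a coordinate ball, $\varphi+b|z|^2-b'$ is negative and $m$-subharmonic for suitable constants $b,b'$ independent of $\varphi$. By Theorem \ref{main}, this family is bounded in $L^q(X)$ for $q<nm/(n-m)$ and in $W^{1,q}(X)$ for $q<2$. The same bounds hold on its closure in $L^1(X)$.

\subsection{Convergence of $m$-subharmonic functions}
Suppose that $m$-subharmonic functions $u_j$ converge in $L^1_{loc}$. By Property \ref{p2}, the estimates (\ref{l1}) and (\ref{l2}) remain available, with the total variation of $\Delta_\omega f$ in place of its $L^1$ norm. Hence the $u_j$ are locally uniformly bounded above, and their gradients converge in $L^1_{loc}$. Theorem \ref{main} and H\"older's inequality then show that $u_j$ converges in $L^q_{loc}$ for all $q<nm/(n-m)$ and in $W^{1,q}_{loc}$ for all $q<2$.

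\subsection{Other cones}
Assumption \ref{cone} holds for the closure of every cone admitted in the complex theory of \cite{Zh}. One example is the cone of matrices whose $k$ smallest eigenvalues have nonnegative sum. Theorem \ref{gcut} applies to all of these cones. Lemma \ref{mass} relies on the divergence structure of $\sigma_k$, so our argument does not determine the optimal integrability exponent for them.

\end{document}
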